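\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{construction}[proposition]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\bar{\mathbb{F}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\DM}{\mathcal{DM}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\NAlg}{\mathrm{NAlg}}
\newcommand{\NSym}{\mathrm{NSym}}
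\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\et}{\text{\'et}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sC}{\mathsf{C}}
\DeclareMathOperator*{\colim}{colim}

\title{A motivic Mandell theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a perfect field and $p$ a prime invertible in $k$; if $p=2$, assume that $-1$ is a sum of squares in $k$. The motivic cochains $\bar C^*(X)$ of a motivic space $X$, with coefficients in $\Fb_p$, form a normed spectrum. Suppose that the mod $p$ motive of $X$ is connected, Tate and of finite type. We show that for every motivic space $Y$, the space of normed algebra maps $\bar C^*(X) \to \bar C^*(Y)$ is the space of maps from $Y$ to the Bousfield--Kan completion of $X$. This applies for example if $X$ is a connected motivic sphere, a flag variety or $BGL_r$. The main step is a presentation of the cochains on motivic Eilenberg--Mac Lane spaces as normed algebras with one generator and one relation.
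\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection*{Norms and normed spectra}
A \emph{normed spectrum} over a field $k$, in the sense of Bachmann and Hoyois \cite{BH}, is a motivic spectrum $E$ with a coherent system of multiplications $q_\otimes E_Z \to E_S$, one for each finite \'etale morphism $q: Z \to S$ of smooth $k$-schemes. Using only fold maps, one obtains an $E_\infty$-ring.

For effective homotopy modules, Bachmann \cite{Ba} determined what this structure amounts to. Over a perfect field of characteristic $\ne 2$, and after inverting the exponential characteristic, it is exactly the structure of a Tambara functor. In that setting the higher coherences carry no information. One would like to know what they encode in general. In this article we show that they encode a large part of \emph{unstable} motivic homotopy theory.

\subsection*{Cochains}
Our model is Mandell's theorem \cite{Mandell}. It says that $X \mapsto C^*(X; \Fb_p)$ is a fully faithful contravariant functor from connected, $p$-complete, nilpotent spaces of finite $p$-type to $E_\infty$-algebras over $\Fb_p$.

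Write $H = H\F_p$ and $\bar H = H\Fb_p$ for the motivic cohomology spectra. They are normed, and so for any motivic space $X$ the function spectra
\[ C^*(X) = \iHom(\Sigma^\infty_+ X, H) \quad\text{and}\quad \bar C^*(X) = \iHom(\Sigma^\infty_+ X, \bar H) \]
are normed algebras over $H$ and $\bar H$ respectively. We denote the categories of such algebras by $\NAlg_H$ and $\NAlg_{\bar H}$.

\subsection*{Spaces of finite Tate type}
For pointed $X$, put $\Mt(X) = H \wedge \Sigma^\infty X$. We say that $X$ is \emph{of finite Tate type} if $\Mt(X)$ can be approximated arbitrarily well by finite extensions of Tate motives $H(n)[m]$ with $0 \le n < m$; see Definition \ref{def:tate}. Examples are the spheres $S^{m,n}$ with $0 \le n < m$, finite complexes built from them, split flag varieties, and $BGL_r$.

The functor $\mathbb T = \Omega^\infty \Mt$ is a monad on pointed motivic spaces. The \emph{Bousfield--Kan completion} of $X$ is
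\[ X^\wedge = \Tot \mathbb T^{\bullet+1} X. \]
This is the motivic form of the $p$-completion of \cite{BK}, and the target of the unstable motivic Adams resolution. The convergence of such resolutions is studied in \cite{BEM}. We call $X$ \emph{complete} if $X \to X^\wedge$ is an equivalence.

\subsection*{Main results}
Let $k$ be a perfect field and $p \ne \operatorname{char}(k)$ a prime. If $p = 2$, assume that $-1$ is a sum of squares in $k$.

\begin{theorem*}[see Theorem \ref{thm:main}]
Let $X$ be a pointed motivic space of finite Tate type and $Y$ any motivic space. There is a natural equivalence
\[ \Map(Y, X^\wedge) \simeq \Map_{\NAlg_{\bar H}}(\bar C^*(X), \bar C^*(Y)). \]
\end{theorem*}

There is no condition on $Y$; it may be any smooth variety. Taking $X = BGL_r$, we obtain a description of $p$-complete vector bundles on $Y$ as systems of Chern classes which are coherently compatible with norms. Taking $X = S^{m,n}$, we find that the unstable homotopy sheaves of the completed sphere are determined by a normed structure on $\bar H \oplus \bar H(-n)[-m]$.

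\begin{corollary*}[see Corollary \ref{cor:main}]
The functor $\bar C^*$ is fully faithful on complete motivic spaces of finite Tate type. Two spaces of finite Tate type with equivalent normed cochains have equivalent completions.
\end{corollary*}

The heart of the proof is the following result. Write $K(m,n)$ for the space representing $H^{m,n}(-,\F_p)$, and $\NSym(x)$ for the free normed $H$-algebra on a class $x$ of cohomological bidegree $(m,n)$.

\begin{theorem*}[see Theorem \ref{thm:AS}]
Let $m \ge 2n \ge 0$ and $m > 0$. There is a Frobenius class $\varphi \in \NSym(x)$ of bidegree $(m,n)$ such that $C^*(K(m,n))$ is the normed $H$-algebra generated by $x$ subject to the single relation $x = \varphi$.
\end{theorem*}

For $n > 0$ the class $\varphi$ is not a $p$-th power operation of $E_\infty$-algebras; it exists because of the norms (Remark \ref{rmk:norms-needed}).

Two cases are left open. We do not know whether the Tate hypothesis on the target $X$ can be removed, and we do not treat the prime $2$ over formally real fields. See Remark \ref{rmk:limits}.

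The overall strategy is Mandell's, and his presentation of the cochains on $K(\F_p,m)$ is an input to ours. Another essential input is the splitting of the motive of $K(m,n)$, due to Voevodsky \cite{V-EM} and Hoyois--Kelly--{\O}stv{\ae}r \cite{HKO}. Further variants of Mandell's theorem in topology can be found in \cite{Toen,BB}. In the motivic setting, Guzman \cite{Guzman} extended Goerss's theorem on strict simplicial coalgebras to presheaves. To our knowledge there is no earlier motivic result of Mandell's type.

Motivic extended powers and their power operations are due to Bachmann--Elmanto--Heller \cite{BEH1,BEH2}. At the prime $2$, operations like those of Section \ref{sec:free} also appear in \cite{BBDO}. Bachmann and Hopkins \cite{BHop} use norms to describe Eilenberg--Mac Lane spaces when $p$ \emph{equals} the characteristic. They also mention their Hopf algebraic description of the homology modulo $\tau$ of these spaces in characteristic zero, which is close in spirit to our Section \ref{sec:generation}.

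\subsection*{Overview of the article}
Section \ref{sec:background} fixes notation and states the results that we quote.

In Section \ref{sec:free} we compute the cyclic extended powers of certain Tate motives. We deduce that the relevant free normed algebras have projective homotopy groups, and we construct power operations, among them $\varphi$.

In Section \ref{sec:generation} we show that over an algebraically closed field these operations generate the cohomology of $K(m,n)$. After inverting $\tau$ this is the theorem of Cartan and Serre. The point is that the resulting classes are not divisible by $\tau$.

In Section \ref{sec:AS} we prove the presentation of $C^*(K(m,n))$. After inverting $\tau$ it is Mandell's. A Hopf algebra argument shows that imposing the relation $x = \varphi$ creates no $\tau$-torsion, and Nakayama's lemma takes us to general fields.

In Section \ref{sec:tate} we study motives of finite Tate type and prove an Eilenberg--Moore theorem for them.

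In Section \ref{sec:main} we prove the main theorem. The Postnikov tower of a motivic sphere is not built from the spaces $K(m,n)$, so we use the Bousfield--Kan resolution in its place.

\subsection*{Use of $\infty$-categories}
Categories, limits and colimits are meant in the $\infty$-categorical sense. The exceptions are Section \ref{sec:generation} and parts of Section \ref{sec:AS}, where we work with ordinary graded rings and modules.

\section{Background and notation}
\label{sec:background}

Throughout, $k$ is a perfect field and $p$ is a prime invertible in $k$. We write $\zeta_p$ for a primitive $p$-th root of unity. The additional hypothesis for $p=2$ is imposed in Sections \ref{sec:AS} and \ref{sec:main}.

\subsection*{Motives}
Let $\DM(k)$ be the category of $H$-modules in $\SH(k)$. It is equivalent to Voevodsky's category of motives with $\F_p$-coefficients \cite{HKO}. We put
\[ M(X) = H \wedge \Sigma^\infty_+ X, \qquad N^\vee = \iHom_H(N,H), \qquad K(N) = \Omega^\infty N, \qquad K(m,n) = K(H(n)[m]). \]
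We index cohomologically, setting
\[ V_{d,w} = H(-w)[-d] \quad\text{and}\quad \pi^{d,w} N = [V_{d,w}, N]. \]
We call $d$ the \emph{degree} and $w$ the \emph{weight}.

By the norm residue theorem \cite{V-BK}, for smooth $U$ we have
\begin{equation} \label{eq:vanishing}
H^{d,w}(U, \F_p) = 0 \quad\text{if } d < 0 \text{ or } w < 0.
\end{equation}
Moreover, if $\zeta_p \in k$ then $\Lambda = \Lambda_k := \pi^{**} H$ is the polynomial ring $H^*_{\et}(k,\F_p)[\tau]$. Here $\tau$ has bidegree $(0,1)$ and $H^j_{\et}$ lies in bidegree $(j,j)$.

We call a motive \emph{projective} if it is a retract of a sum of objects $V_{d,w}$. On projective motives, $\pi^{**}$ takes values in projective $\Lambda$-modules and is compatible with tensor products and with extension of the base field.

\subsection*{Connectivity}
We call $N$ \emph{$r$-connective} if it lies in the subcategory generated under colimits and extensions by the $M(U)[r]$, for $U \in \Sm_k$. Connectivities add under tensor products. The homotopy sheaves of an $r$-connective motive vanish below degree $r$ \cite{Morel}. For $n \ge 0$ the motive $H(n)[m]$ is $(m-n)$-connective and no more, since its lowest homotopy sheaf is $\underline{K}^M_n/p$.

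The functor $M$ is the composite of $X \mapsto \F_p[X]$ and an exact functor from complexes of Nisnevich sheaves to $\DM(k)$. The latter sends $r$-connective complexes to $r$-connective motives. Connectivity estimates for motives of spaces may thus be verified on stalks.

We say that a tower $N \to \dots \to N_2 \to N_1$ under $N$ \emph{converges} if the connectivity of the fiber of $N \to N_s$ tends to infinity.

\begin{lemma} \label{lem:conv}
\leavevmode
\begin{enumerate}
\item If $Q$ is $r$-connective, $U \in \Sm_k$ and $m < r$, then $[Q \otimes M(U), H(n)[m]] = 0$ for all $n$. The same holds with $\bar H$ in place of $H$.
\item If $N \to N_\bullet$ converges, then $N^\vee \simeq \colim N_s^\vee$, $\iHom_H(N, \bar H) \simeq \colim \iHom_H(N_s, \bar H)$ and $K(N) \simeq \lim K(N_s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The class of $Q$ satisfying (1) is closed under colimits and extensions, and contains the generators by \eqref{eq:vanishing}. The first two assertions of (2) follow from (1) by mapping in the compact generators $M(U)(-n)[-m]$. The last one holds because smooth $k$-schemes have finite Nisnevich cohomological dimension.
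\end{proof}

\subsection*{Normed cochains}
Let $\NAlg$ be the category of $\Sm$-normed spectra over $k$. Its forgetful functor to $E_\infty$-rings is conservative and preserves limits and colimits \cite[Proposition 7.6]{BH}. So pushouts are relative tensor products, and sifted colimits are computed on underlying spectra. The spectra $HR$ are normed, naturally in the commutative ring $R$ \cite[\S14.1, Remark 14.6]{BH}.

Let $f: U \to \Spec k$ be smooth. Restriction of normed spectra from $\Sm_k$ to $(\Sm_k)_{/U}$ has a right adjoint lifting $f_*$ \cite[Proposition 7.6]{BH}. For $A \in \NAlg$, the normed spectrum $A^U = f_* f^* A$ therefore represents $A' \mapsto \Map(f^*A', f^*A)$, and this makes it functorial in $U$. It is an $\A^1$-invariant Nisnevich sheaf in $U$. Hence it extends to a functor $X \mapsto A^X$ sending colimits of motivic spaces to limits. We put $C^*(X) = H^X$ and $\bar C^*(X) = \bar H^X$. The underlying $E_\infty$-algebra of $C^*(X)$ is $M(X)^\vee$.

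\begin{definition}
For $A \in \NAlg_H$, let $\Spec A$ be the motivic space $U \mapsto \Map_{\NAlg_H}(A, \bar C^*(U))$. Thus for any motivic space $Y$,
\begin{equation} \label{eq:adj}
\Map(Y, \Spec A) \simeq \Map_{\NAlg_H}(A, \bar C^*(Y)).
\end{equation}
The map $C^*(X) \to \bar C^*(X)$ corresponds to a natural map $\alpha_X: X \to \Spec C^*(X)$. Borrowing a term from \cite{Toen}, we call $X$ \emph{affine} if $\alpha_X$ is an equivalence.
\end{definition}

Note that $\Spec$ sends colimits to limits.

\subsection*{\'Etale realization}
Let $k$ be algebraically closed, so that $\Lambda = \F_p[\tau]$. By rigidity \cite{CD}, \'etale localization is a colimit-preserving symmetric monoidal functor $\real: \DM(k) \to D(\F_p)$ which inverts $\tau$. If $N$ is projective then
\begin{equation} \label{eq:real}
\pi^{**} N \subset (\pi^{**} N)[\tau^{-1}] \cong H^*(\real N)[\tau^{\pm 1}].
\end{equation}
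In particular, a class in $\pi^{**}N$ is determined by its bidegree and its realization. Over a general field, ``realization'' will mean realization after base change to an algebraic closure.

Suppose that $X$ receives an \'etale-local equivalence from the constant sheaf on a space $X_0$. Then $\real M(X) \simeq C_*(X_0;\F_p)$, and there is a map of $E_\infty$-algebras $\real C^*(X) \to C^*(X_0;\F_p)$. This applies to $X = K(m,n)$ and $X_0 = K(\F_p,m)$, because $\tau^n: K(m,0) \to K(m,n)$ is an \'etale-local equivalence \cite[Theorem 10.2]{MVW}.

\subsection*{Eilenberg--Mac Lane spaces}
The spaces $K(m,n)$ commute with extension of the base field. For $K(1,1) = B_{\et}\mu_p$ we have \cite[\S6]{V-red}
\begin{equation} \label{eq:bmu}
M(B_{\et}\mu_p) \simeq \bigoplus_{i \ge 0} H(\lceil i/2 \rceil)[i].
\end{equation}

\begin{theorem}[Voevodsky {\cite[\S3]{V-EM}}, Hoyois--Kelly--{\O}stv{\ae}r {\cite[\S3]{HKO}}] \label{thm:voev}
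If $m \ge 2n \ge 0$, then $M(K(m,n))$ is a direct sum of motives $H(n')[m']$ with $m' \ge 2n' \ge 0$.
\end{theorem}

Let $m \ge 2n \ge 0$ and $m > 0$. Apply the theorem over the prime field and realize. We see that each $m'$ occurs only finitely often, and that $\Mt(K(m,n))$ has exactly one summand with $m' \le m$, for which $m' = m$. Since $m' - n' \ge m'/2$, the finite partial sums form a convergent tower. By Lemma \ref{lem:conv}, $C^*(K(m,n))$ is therefore the sum of the corresponding objects $V_{m',n'}$.

It follows that $C^*(K(m,n))$ is projective, commutes with field extensions and satisfies the K\"unneth formula, and that
\[ \real C^*(K(m,n)) \simeq C^*(K(\F_p,m);\F_p). \]
The tautological class $\iota \in \pi^{m,n} C^*(K(m,n))$ realizes to the fundamental class.

\section{Free normed algebras on spheres}
\label{sec:free}

In this section we study the free normed $H$-algebra on $V_{d,w}$, for $d \ge 2w$.

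Let $G \subset \Sigma_j$ be a subgroup and $W$ a faithful representation of $G$. Choose $G$-stable open subschemes $E_r \subset W^r$ on which $G$ acts freely, such that $E_r \times 0 \subset E_{r+1}$ and the codimension of the complement tends to infinity. Put $B_r = E_r/G$. Let $f_r: B_r \to \Spec k$ be the structure map and $q_r: Z_r \to B_r$ the associated finite \'etale cover of degree $j$. For $N \in \DM(k)$ set
\[ D_G N = \colim_r f_{r\sharp}\, q_{r\otimes} (N_{Z_r}), \]
using the norms of $H$-modules \cite[Proposition 7.6(4)]{BH}.

The space $E_\infty = \colim E_r$ is contractible, and remains so after twisting by any $G$-torsor \cite[\S4.2]{MV}. Hence $D_G N$ is the motivic colimit over $B_{\et}G$ of \cite{BEH1}, and is independent of the choices. The free normed $H$-algebra on $V = V_{d,w}$ is \cite[\S16.4]{BH}
\[ \NSym(V) = \bigoplus_{j \ge 0} D_{\Sigma_j} V. \]

The following properties are standard; compare \cite{BEH1}.

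\begin{lemma} \label{lem:ext}
Let $N, N' \in \DM(k)$.
\begin{enumerate}
\item $D_G$ commutes with filtered colimits and field extensions. We have $D_{G \times G'} N \simeq D_G N \otimes D_{G'} N$ and $D_{G \wr C_p} N \simeq D_{C_p} D_G N$.
\item $D_{C_p}(N \oplus N')$ is the sum of $D_{C_p} N$, $D_{C_p} N'$ and finitely many motives $N^{\otimes a} \otimes N'^{\otimes (p-a)}$.
\item If the index of $G$ in $\Sigma_j$ is prime to $p$, then $D_{\Sigma_j} N$ is a retract of $D_G N$.
\item The natural map $(N^{\otimes j})_{hG} \to D_G N$ becomes an equivalence after realization.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Norms preserve filtered colimits and commute with base change. For $G \times G'$ use the schemes $E_r \times E_r'$. For the wreath product, let $E'_r \to B'_r$ be the torsors chosen for $C_p$. The Weil restriction of $E'_r \times B_r$ along $E'_r \to B'_r$ is $(E'_r \times E_r^p)/(G \wr C_p)$. So the distributivity of norms over $f_\sharp$ \cite[Propositions 5.10 and 7.6(4)]{BH} identifies the $r$-th stage of $D_{G \wr C_p} N$ with the $r$-th stage of $D_{C_p}$ applied to the $r$-th stage of $D_G N$. Now pass to the colimit.

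(2) Distributivity over sums yields one summand for each $C_p$-orbit in $\{0,1\}^p$. The two fixed points give the first two summands. A free orbit contributes $M(E_\infty) \otimes N^{\otimes a} \otimes N'^{\otimes (p-a)}$.

(3) Let $g: E_r/G \to E_r/\Sigma_j$ be the projection. For any motive $\mathcal E$ over the target, the composite $\mathcal E \to g_* g^* \mathcal E \simeq g_\sharp g^* \mathcal E \to \mathcal E$ is multiplication by the degree of $g$. These maps are compatible as $r$ varies.

(4) The pullback of $q_{r\otimes} N$ to $E_r$ is $N^{\otimes j}$ with the permutation action. This gives maps $(M(E_r) \otimes N^{\otimes j})_{hG} \to f_{r\sharp} q_{r\otimes} N$, whose colimit is the map in question. They become equivalences of \'etale motives, by descent along $E_r \to B_r$.
\end{proof}

For $G = \Sigma_j$, the map in (4) is the $j$-th component of the map from the free $E_\infty$-algebra to the free normed algebra. Hence $\real \NSym(V_{d,w})$ is the free $E_\infty$-algebra $\Sym(\F_p[-d])$.

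\begin{proposition} \label{prop:cyclic}
Suppose that $\zeta_p \in k$. Let $d, w \in \Z$ with $d \ge 2w$. Then
\[ D_{C_p} V_{d,w} \simeq \bigoplus_{a \le (p-1)d} V_{d+a,\ \min(pw,\ w + \lfloor a/2 \rfloor)}. \]
In every summand, the degree is at least twice the weight.
\end{proposition}
\begin{proof}
Put $c = d - 2w$, so that $V_{d,w} = V_{2w,w} \otimes H[-c]$. Write $q: E_r \to B_r$ for the $C_p$-torsor. The norm $q_\otimes$ is symmetric monoidal and sends Thom objects to Thom objects \cite[\S4]{BH}. By the Thom isomorphism, $q_\otimes V_{2w,w} \simeq V_{2pw,pw}$ compatibly in $r$. Hence
\[ D_{C_p} V_{d,w} \simeq V_{2pw,pw} \otimes D_{C_p}(H[-c]). \]

On pointed finite sets $q_\otimes$ is given by Weil restriction, and it preserves geometric realizations. So $q_\otimes S^c$ is the twist by $E_r$ of the pointed simplicial $C_p$-set $(S^c)^{\wedge p}$. This is obtained from the diagonal $S^c$ by attaching finitely many free cells. Therefore the cofiber of $H[c] \to q_\otimes H[c]$ is a finite extension of shifts of the self-dual motive $q_\sharp H$, compatibly in $r$. Dualize, apply $f_{r\sharp}$ and pass to the colimit. Since $M(E_\infty) = H$ and $C_p \cong \mu_p$, we get a fiber sequence
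\[ F \to D_{C_p}(H[-c]) \to M(B_{\et}\mu_p)[-c] \]
in which $F$ is a finite extension of shifts of $H$.

By \eqref{eq:vanishing} and \eqref{eq:bmu}, there are no non-zero maps from $\Mt(B_{\et}\mu_p)[-c]$ to $F[1]$. Hence
\[ D_{C_p}(H[-c]) \simeq F' \oplus \Mt(B_{\et}\mu_p)[-c], \]
where $F'$ is a finite extension of shifts of $H$. As $H^{*,0}(k,\F_p) = \F_p$, it is a sum of such shifts. By Lemma \ref{lem:ext}(4), the realization of the left hand side has one-dimensional homology in each degree $\ge -pc$ and none below. It follows that $F' = \bigoplus_{i=c}^{pc} H[-i]$.

After tensoring with $V_{2pw,pw}$, the motive $F'$ gives the summands with $2w(p-1) \le a \le (p-1)d$, all of weight $pw$. The $i$-th summand of \eqref{eq:bmu}, for $i \ge 1$, gives $a = 2w(p-1) - i$ and weight $pw - \lceil i/2 \rceil = w + \lfloor a/2 \rfloor$. This proves the formula. The last assertion holds because $d + a \ge 2(w + \lfloor a/2 \rfloor)$.
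\end{proof}

\begin{corollary} \label{cor:projective}
If $\zeta_p \in k$ and $d \ge 2w$, then $\NSym(V_{d,w})$ is projective.
\end{corollary}
\begin{proof}
Consider the class of countable sums of motives $V_{d',w'}$ with $d' \ge 2w'$. It is closed under tensor products. It is closed under $D_{C_p}$, by Proposition \ref{prop:cyclic} and Lemma \ref{lem:ext}(1,2). A Sylow $p$-subgroup of $\Sigma_j$ is a product of iterated wreath powers of $C_p$, so we conclude by Lemma \ref{lem:ext}(1,3).
\end{proof}

\begin{construction} \label{con:ops}
Suppose that $\zeta_p \in k$. Let $A \in \NAlg_H$ and $y \in \pi^{d,w} A$ with $d \ge 2w$. Let $s \ge 0$ and $\epsilon \in \{0,1\}$ satisfy $2s + \epsilon \le d$. Restrict the map
\[ D_{C_p} V_{d,w} \to D_{\Sigma_p} V_{d,w} \to A \]
induced by $y$ to the summand with $a = 2s(p-1) + \epsilon$. This yields a class
\[ \beta^\epsilon P^s y \in \pi^{d+a,\ w + (p-1)\min(w,s)} A, \]
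natural in $A$. Its degree is again at least twice its weight.

The realization of $D_{C_p} V_{d,w}$ has only one class in each degree. So after rescaling the summands, these operations realize to the classical operations $\beta^\epsilon P^s$ on $E_\infty$-algebras \cite{May}. For $p = 2$ we use the convention $\beta^\epsilon P^s = Sq^{2s+\epsilon}$. On the cochains of a topological space, the classical operations are the Steenrod operations, and $P^0$ is the identity.
\end{construction}

For the rest of this section and in the next two, fix $m \ge 2n \ge 0$ with $m > 0$, and put
\[ K = K(m,n), \qquad V = V_{m,n}, \qquad S = \NSym(V). \]
Let $x \in \pi^{m,n} S$ be the generator and $\ev: S \to C^*(K)$ the normed map with $\ev(x) = \iota$.

\begin{lemma} \label{lem:frob}
There is a class $\varphi \in \pi^{m,n} D_{\Sigma_p} V \subset \pi^{m,n} S$, defined over the prime field, which satisfies $\ev(\varphi) = \iota$ and realizes to $P^0 x$.
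\end{lemma}
\begin{proof}
We may assume that $k$ is the prime field. Put $k' = k(\zeta_p)$. Over $k'$ we have the class $\varphi' = P^0 x$, of bidegree $(m,n)$.

Only the summand of $C^*(K)$ of degree $m$ contributes to $\pi^{m,n} C^*(K)$. This follows from \eqref{eq:vanishing} and from $H^{m,n}(k',\F_p) = 0$, which holds since $m > n$. So this group has the form $H^{0,j}(k',\F_p)$, and realization is injective on it. Since $\ev(\varphi')$ and $\iota$ both realize to the fundamental class, they are equal.

Let $\varphi$ be the transfer of $\varphi'$ to $k$, divided by $[k':k]$. Then $\ev(\varphi) = \iota$. The realization of $\varphi$ lies in the group $H^m((\F_p[-m])^{\otimes p}_{h\Sigma_p})$, which is spanned by $P^0 x$, and it maps to the fundamental class. So it equals $P^0 x$.
\end{proof}

\begin{remark} \label{rmk:norms-needed}
The categorical extended power $(V^{\otimes p})_{h\Sigma_p}$ is a colimit of shifts of $H(-pn)$. If $n > 0$, then by \eqref{eq:vanishing} it has no non-zero classes of weight $n$. Thus $\varphi$ does not come from the underlying $E_\infty$-structure.
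\end{remark}

\section{Generators for the cohomology of Eilenberg--Mac Lane spaces}
\label{sec:generation}

Throughout this section $k$ is algebraically closed. We write $\sS = \pi^{**} S$ and $\sC = \pi^{**} C^*(K)$. Our aim is to prove the following.

\begin{proposition} \label{prop:generation}
The map $\ev: \sS \to \sC$ is surjective.
\end{proposition}

We first recall some facts about the classical Steenrod algebra. Let $I = (\epsilon_0, r_1, \epsilon_1, r_2, \dots)$ be a sequence with $\epsilon_i \in \{0,1\}$ and $r_i \ge 0$, almost all zero. Define integers $s_i$, almost all zero, by $s_i = r_i + \epsilon_i + p s_{i+1}$. Put
\[ \theta_I = \beta^{\epsilon_0} P^{s_1} \beta^{\epsilon_1} P^{s_2} \cdots, \qquad \omega_I = \tau_0^{\epsilon_0} \xi_1^{r_1} \tau_1^{\epsilon_1} \xi_2^{r_2} \cdots, \qquad e(I) = \sum \epsilon_i + 2 \sum r_i. \]
Here $\tau_i$ and $\xi_i$ are Milnor's generators of the dual Steenrod algebra. For $p = 2$ they stand for $\zeta_{i+1}$ and $\zeta_i^2$, where the $\zeta_i$ are the usual polynomial generators. The $\theta_I$ are the admissible monomials and $e(I)$ is the excess. Write $|I|$ for the degree of $\theta_I$. We use two classical results.

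\begin{enumerate}
\item[(M)] In each degree, the matrix $\langle \theta_I, \omega_J \rangle$ is triangular for a suitable total order, with diagonal entries $\pm 1$ \cite[Lemma 8 and Appendix 1]{Milnor}.
\item[(CS)] The ring $H^*(K(\F_p,m);\F_p)$ is free graded commutative (polynomial if $p=2$) on the classes $\theta_I \iota$, where $I$ runs through a certain set $\mathcal G$ of sequences with $e(I) \le m$ \cite{Cartan,Serre}.
\end{enumerate}

For $e(I) \le m$, use Construction \ref{con:ops} to define
\[ y_I = \beta^{\epsilon_0} P^{s_1}(\beta^{\epsilon_1} P^{s_2}(\cdots \iota)) \in \sC. \]
This makes sense. Indeed, $2s_i + \epsilon_{i-1}$ exceeds the degree of $\beta^{\epsilon_i} P^{s_{i+1}} \cdots$ by at most $e(I)$, so each operation is applied to a class of large enough degree. Also $P^0 \iota = \iota$, so it does not matter where we begin. The class $y_I$ lies in the image of $\ev$ and realizes to $\theta_I \iota$. Denote its weight by $w(I)$.

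\begin{lemma} \label{lem:weight}
Write $\omega_I$ as a product of generators, and give the factors $\tau_i$ and $\xi_i$ the index $i$. If there are fewer than $n$ factors, append factors $1$, of index $0$, until there are $n$. Then $w(I) = \sum p^i$, where $i$ runs through the indices of the $n$ factors of largest index.
\end{lemma}
\begin{proof}
For $i \ge 1$ there are $c_i = r_i + \epsilon_i$ factors of index $i$, and $s_i = c_i + p s_{i+1}$. Let $n_i$ be the number of these among the $n$ chosen factors. Put
\[ \nu_i = n - \sum_{j \ge i} n_j, \qquad \sigma_i = \sum_{j \ge i} n_j p^{j-i}. \]
Then $n_i = \min(c_i, \nu_{i+1})$ and $\sigma_i = n_i + p \sigma_{i+1} \le s_i$. Let $w_i$ be the weight of $\beta^{\epsilon_{i-1}} P^{s_i}(\cdots \iota)$, so that $w_i = w_{i+1} + (p-1) \min(w_{i+1}, s_i)$. We show by descending induction that $w_i = \nu_i + p \sigma_i$. For large $i$ both sides equal $n$.

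Assume the formula for $i+1$. If $\nu_{i+1} > 0$, then $n_j = c_j$ for all $j > i$, so $s_{i+1} = \sigma_{i+1}$ and
\[ \min(w_{i+1}, s_i) = \min(\nu_{i+1}, c_i) + p \sigma_{i+1} = \sigma_i. \]
If $\nu_{i+1} = 0$, then $w_{i+1} = p \sigma_{i+1} = \sigma_i \le s_i$, so again the minimum is $\sigma_i$. In both cases
\[ w_i = \nu_{i+1} + p \sigma_{i+1} + (p-1) \sigma_i = \nu_i + p \sigma_i. \]
The case $i = 1$ is the assertion.
\end{proof}

The next lemma adapts Serre's method of detecting operations on products of classifying spaces \cite{Serre}, keeping track of weights.

\begin{lemma} \label{lem:indep}
The classes $y_I$ with $e(I) \le m$ are linearly independent in $\sC/\tau$.
\end{lemma}
\begin{proof}
Let $\omega$ be a homogeneous element of the dual Steenrod algebra. A \emph{test for $\omega$ of type $(a,b;w)$} consists of
\begin{itemize}
\item a finite product $Y$ of copies of $B_{\et}\mu_p$ and of the constant space $B\Z/p$,
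\item a class $z \in H^{a,b}(Y,\F_p)$, and
\item a map $h: H(w)[a + |\omega|] \to M(Y)$,
\end{itemize}
subject to the following condition. There is $\lambda \in \F_p^\times$ such that, after realization, $\langle \theta z, h \rangle = \lambda \langle \theta, \omega \rangle$ for all Steenrod operations $\theta$ of degree $|\omega|$. By the Cartan formula, the product of tests for $\omega$ and $\omega'$ is a test for $\omega \omega'$, and the types add.

Let $u \in H^1(B\Z/p;\F_p)$ be a generator and $v = \beta u$. Milnor's generators are characterized by
\[ \theta u = \langle \theta, 1 \rangle u + \sum_i \langle \theta, \tau_i \rangle v^{p^i}, \qquad \theta v = \sum_i \langle \theta, \xi_i \rangle v^{p^i} \qquad (\xi_0 = 1). \]
By \eqref{eq:bmu}, the classes $u$ and $v$ lift to classes of weight $1$ on $B_{\et}\mu_p$. The homology classes dual to $u$ and $v^{p^i}$ lift to classes of weights $1$ and $p^i$. On the constant space everything lifts to weight $0$. We thus have tests of the following types.
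\[
\begin{array}{c|ccc}
 & 1 & \tau_i & \xi_i \\ \hline
B_{\et}\mu_p & (1,1;1) & (1,1;p^i) & (2,1;p^i) \\
B\Z/p & (1,0;0) & (1,0;0) & (2,0;0)
\end{array}
\]

Now let $e(J) \le m$ and factor $\omega_J$ as in Lemma \ref{lem:weight}. Use the first row for the $n$ chosen factors and the second row for the others. The product is a test for $\omega_J$ of type $(a,n;w(J))$. If no factors $1$ were appended, then $a = e(J) \le m$. Otherwise there are exactly $n$ factors, so $a \le 2n \le m$. Multiplying by tests for $1$ from the second row, we arrange that $a = m$.

The class $z$ now defines a map $Y \to K$. Composing with $h$ we get $h_J: H(w(J))[m+|J|] \to M(K)$. Pairing with $h_J$ is a $\Lambda$-linear map $\sC \to \Lambda$. By naturality of the operations, for $|I| = |J|$ it sends $y_I$ to
\[ \lambda_J \langle \theta_I, \omega_J \rangle\, \tau^{w(I) - w(J)}, \qquad \lambda_J \in \F_p^\times. \]
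(In particular the coefficient vanishes if the exponent is negative.) Fix a degree, and let $I$ and $J$ range over the finitely many sequences of that degree and of excess $\le m$. By (M), the resulting matrix over $\Lambda$ is triangular with diagonal entries in $\F_p^\times$. It is thus invertible modulo $\tau$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generation}]
The addition on $K$ makes $\sC$ a Hopf algebra over $\Lambda$. It is connected with respect to the degree, and free of finite rank in each degree. The $y_I$ are primitive, by \eqref{eq:real}. Let $\mathsf P$ be the free graded commutative $\Lambda$-algebra (polynomial if $p = 2$) on primitive generators $y_I$, for $I \in \mathcal G$. It suffices to show that the map of Hopf algebras $\mathsf P \to \sC$ is surjective.

Suppose that $e(I) \le m$ and that $y_I$ has degree $d = 2s + \epsilon$, with $\epsilon = 0$ if $p$ is odd. Then $\beta^\epsilon P^s \theta_I$ is an admissible monomial $\theta_{I'}$ of excess $m$, and $\theta_{I'} \iota = (\theta_I \iota)^p$. Since $d \ge 2w(I)$, we have $s \ge w(I)$ and so $w(I') = p\, w(I)$. Hence $y_{I'} = y_I^p$, by \eqref{eq:real}.

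The primitives of $\mathsf P/\tau$ have a basis consisting of the generators and the iterated $p$-th powers of the polynomial generators. By the previous paragraph these map to classes $y_I$ with $e(I) \le m$, and by (CS) the sequences $I$ which occur are distinct. By Lemma \ref{lem:indep}, the map $\mathsf P/\tau \to \sC/\tau$ is injective on primitives. It is therefore injective \cite[Proposition 3.9]{MM}. By (CS) and \eqref{eq:real}, source and target have the same finite dimension in each degree. So the map is bijective, and we conclude by the graded Nakayama lemma.
\end{proof}

\section{Normed cochains I: the Artin--Schreier presentation}
\label{sec:AS}

In this section we prove the presentation of $C^*(K)$ and deduce that $K$ is affine. If $p = 2$, we assume that $-1$ is a sum of squares in $k$.

We will need a freeness criterion. In it, the bialgebra may carry further gradings, which are preserved by $\psi$ and determine the Koszul signs.

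\begin{lemma} \label{lem:free}
Let $A = \bigoplus_{j \ge 0} A_j$ be a connected graded bialgebra over a field. Let $\psi: A \to A$ be a bialgebra map such that $\psi(a) - a \in A_{>j}$ for all $a \in A_j$. Then $\psi$ makes $A$ into a free $A$-module.
\end{lemma}
\begin{proof}
The map $\psi$ preserves the lowest non-zero component of each element, so it is injective. Let $A'$ be its image, and filter $A$ and $A'$ by the subspaces $A_{\le j}$. Choose a basis of $A$ adapted to both the filtration and $A'$. This shows that the filtration induced on $A' \otimes A' \subset A \otimes A$ is the tensor product filtration. Hence $\operatorname{gr} A'$ is a connected graded sub-bialgebra of $\operatorname{gr} A = A$. By Milnor--Moore \cite[Theorem 4.4]{MM}, $A$ is free over $\operatorname{gr} A'$ on a set of homogeneous elements. By induction on the filtration, the same elements form a basis over $A'$.
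\end{proof}

Let $\psi: S \to S$ be the normed map with $\psi(x) = x - \varphi$, and let $S \to H$ be the normed map sending $x$ to $0$. By Lemma \ref{lem:frob} we have $\ev(\psi(x)) = 0$. Choosing a nullhomotopy over the prime field, we obtain a commutative square
\begin{equation} \label{eq:square}
\begin{CD}
S @>\psi>> S \\
@VVV @VV{\ev}V \\
H @>>> C^*(K).
\end{CD}
\end{equation}
Its realization is the corresponding square for $\Sym(\F_p[-m])$, the class $x - P^0 x$ and $C^*(K(\F_p,m);\F_p)$. That square is a pushout of $E_\infty$-algebras, by Mandell \cite[Theorem 6.2]{Mandell}. (He works over $\Fb_p$, and the statement descends to $\F_p$.)

\begin{theorem} \label{thm:AS}
The square \eqref{eq:square} is a pushout in $\NAlg_H$.
\end{theorem}
\begin{proof}
Let $A = S \otimes_S H$ be the pushout.

\textbf{Choice of the field.}
The square commutes with field extensions. Base change along $k(\zeta_p)/k$ is conservative on $\DM(k)$, the degree being prime to $p$. So we may adjoin $\zeta_p$ to $k$ and then replace $k$ by a perfect subfield. In this way we arrange that $\zeta_p \in k$ and $\operatorname{cd}_p(k) < \infty$. Indeed, if $p$ is odd or $\operatorname{char}(k) > 0$, take the subfield generated by $\zeta_p$. Otherwise take a finitely generated subfield in which $-1$ is a sum of squares; it has finite $2$-cohomological dimension by \cite{Serre-cd}.

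\textbf{Reduction to algebra.}
Put $\sS = \pi^{**} S$ and $\sC = \pi^{**} C^*(K)$. Both are projective $\Lambda$-modules, by Corollary \ref{cor:projective} and Theorem \ref{thm:voev}. Let $L$ be the bar complex computing $\mathrm{Tor}^{\sS}_*(\sS, \Lambda)$, where $\sS$ acts on itself via $\psi$. Its terms are tensor powers of $\sS$ over $\Lambda$. We shall prove that
\begin{equation} \label{eq:claim}
\ev: L \to \sC \quad\text{is a quasi-isomorphism.}
\end{equation}
Granting this, the bar spectral sequence for $\pi^{**} A$ collapses, and $\pi^{**} A \cong H_0(L) \cong \sC$. Both $A$ and $C^*(K)$ lie in the localizing subcategory generated by Tate motives, so $A \simeq C^*(K)$.

\textbf{Reduction to an algebraically closed field.}
The cone of \eqref{eq:claim} is a bounded below complex of projective $\Lambda_k$-modules. Tensoring it with $\Lambda_{\bar k}$ gives the corresponding cone over $\bar k$. The map $\Lambda_k \to \Lambda_{\bar k}$ is surjective, and its kernel $\mathfrak n$ is generated by $H^{>0}_{\et}(k,\F_p)$. So $\mathfrak n$ is nilpotent. Suppose that the cone over $\bar k$ is acyclic. Then the lowest homology module $Q$ of the cone over $k$ satisfies $Q = \mathfrak n Q$, and hence vanishes. We may thus assume that $k = \bar k$ and $\Lambda = \F_p[\tau]$.

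\textbf{Flatness.}
The diagonal of $V$ induces a map $\Delta: S \to \NSym(V \oplus V) = S \otimes S$. This makes $\sS$ a bialgebra over $\Lambda$. It has the connected grading $\sS_j = \pi^{**} D_{\Sigma_j} V$. We claim that $\psi$ is a bialgebra map and that $\psi(a) - a \in \sS_{>j}$ for $a \in \sS_j$.

By \eqref{eq:real} both claims may be checked after realization. The operation $P^0$ is additive, so the $E_\infty$-maps $\Delta \psi$ and $(\psi \otimes \psi) \Delta$ agree on $x$, and hence are homotopic. This is the first claim. For the second, let $\psi'$ be the $E_\infty$-map sending $x$ to $-P^0 x$. It multiplies the grading $j$ by $p$. The map $\psi$ is the composite of $\Delta$, $\id \otimes \psi'$ and the multiplication. The component of $\Delta a$ in $\sS_j \otimes \sS_0$ is $a \otimes 1$. For $i > 0$, the component in $\sS_{j-i} \otimes \sS_i$ is sent to $\sS_{j + (p-1)i}$. This proves the second claim.

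Lemma \ref{lem:free} now applies to $\sS/\tau$ and to $H^*(\real S)$. Consequently the complexes $L/\tau$ and $L[\tau^{-1}]$ have homology only in degree $0$.

\textbf{Proof of \eqref{eq:claim}.}
Consider the exact sequence $0 \to L \xrightarrow{\tau} L \to L/\tau \to 0$. Since $H_{i+1}(L/\tau) = 0$ for $i \ge 0$, multiplication by $\tau$ is injective on every $H_i(L)$. Hence $H_i(L) \subset H_i(L[\tau^{-1}])$. This shows that $H_i(L) = 0$ for $i > 0$.

The bar spectral sequence for $\real A$ collapses, again by Lemma \ref{lem:free}. So Mandell's theorem says that $H_0(L)[\tau^{-1}] \to \sC[\tau^{-1}]$ is an isomorphism. It follows that $H_0(L) \to \sC$ is injective. It is surjective by Proposition \ref{prop:generation}.
\end{proof}

\begin{corollary} \label{cor:K-affine}
If $m \ge 2n \ge 0$ and $m > 0$, then $K(m,n)$ is affine.
\end{corollary}
\begin{proof}
We have $\Spec H = *$ and $\Spec S = \bar K := K(\bar H(n)[m])$. The class $\varphi$ defines a natural operation $y \mapsto \varphi(y)$ on $\pi^{m,n}$ of normed $H$-algebras. By Theorem \ref{thm:AS}, $\Spec C^*(K)$ is the fiber of the pointed map $\Spec \psi: \bar K \to \bar K$, which represents $y \mapsto y - \varphi(y)$.

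Let $Y$ be a motivic space. For $y \in H^{m,n}(Y,\F_p)$ we have $\varphi(y) = y$, since this holds for the universal class $\iota$. Next we claim that
\[ \varphi(\lambda y) = \lambda^p \varphi(y) \quad\text{for } \lambda \in \Fb_p \text{ and } y \in H^{m,n}(Y,\Fb_p). \]
By compactness, $\varphi$ factors through some stage $f_{r\sharp} q_{r\otimes} V$ of $D_{\Sigma_p} V$. Thus $\varphi(y)$ is the composite of a fixed map with the adjoint of the norm $N_{q_r}(y)$. Norms are multiplicative, so $N_{q_r}(\lambda y) = N_{q_r}(\lambda) N_{q_r}(y)$. The class $N_{q_r}(\lambda) \in H^{0,0}(B_r,\Fb_p)$ is a locally constant function. It equals $\lambda^p$, as one sees by pulling back to $E_r$, where $q_r$ splits. This proves the claim.

For $i \ge 1$ and $U$ smooth, $\Spec \psi$ induces a group endomorphism of
\[ \pi_i \bar K(U) = \widetilde H^{m,n}(S^i \wedge U_+, \F_p) \otimes \Fb_p. \]
By the above, applied to $Y = S^i \wedge U_+$, it is $y \otimes \lambda \mapsto y \otimes (\lambda - \lambda^p)$. So it is surjective with kernel $\pi_i K(U)$. The sheaves $K$ and $\bar K$ are connected, because $m > n$. Hence $\Spec C^*(K)$ is connected, and its homotopy sheaves map isomorphically onto $\underline\pi_i K \subset \underline\pi_i \bar K$. The composite of $\alpha_K$ with $\Spec C^*(K) \to \bar K$ is the change of coefficients. So $\alpha_K$ is an isomorphism on homotopy sheaves.
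\end{proof}

\section{Motives of finite Tate type}
\label{sec:tate}

In this section we introduce our finiteness condition and show that it is well behaved in fiber sequences.

\begin{definition} \label{def:tate}
Let $c \ge 0$. Write $\cF_c \subset \DM(k)$ for the smallest full subcategory which is closed under extensions and contains $0$ and the motives $H(n)[m]$ with $n \ge 0$ and $m - n \ge c$. Write $\cT_c$ for the class of motives $N$ such that for every $r$ there is a map $N \to N'$ with $N' \in \cF_c$ and $r$-connective fiber.

A pointed motivic space $X$ is \emph{of finite Tate type} if $\Mt(X) \in \cT_1$.
\end{definition}

Objects of $\cT_c$ are $c$-connective, and $\cT_{c+1} = \cT_c[1] \subset \cT_c$.

\begin{example}
The class $\cT_c$ contains every sum $\bigoplus_i H(n_i)[m_i]$ with $n_i \ge 0$ and $m_i - n_i \ge c$ in which each value of $m_i - n_i$ occurs finitely often. So $BGL_r$ is of finite Tate type. So is any connected smooth projective variety paved by affine spaces, such as a split flag variety.

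Finite cell complexes built from the spheres $S^{m,n}$ with $0 \le n < m$ have reduced motives in $\cF_1$. These spheres include $\mathbb P^1$ and $\A^n \setminus 0$ for $n \ge 2$.
\end{example}

\begin{lemma} \label{lem:T}
\leavevmode
\begin{enumerate}
\item Every $N \in \cT_c$ admits a convergent tower with terms in $\cF_c$. Conversely, a motive which admits a convergent tower with terms in $\cT_c$ lies in $\cT_c$.
\item $\cT_c$ is closed under extensions, and $\cT_c \otimes \cT_{c'} \subset \cT_{c+c'}$.
\item For $N, N' \in \cT_0$, the maps $N^\vee \otimes N'^\vee \to (N \otimes N')^\vee$ and $N^\vee \otimes \bar H \to \iHom_H(N, \bar H)$ are equivalences.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F \in \cF_0$. By Lemma \ref{lem:conv}(1) there is $b$ such that $[Q,F] = 0$ for all $b$-connective $Q$. Hence any map $N \to F$ factors through any map $N \to N'$ with $b$-connective fiber. This lets us construct the tower in (1) step by step. The converse follows by composing approximations.

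For (2), let $N$ be the fiber of $N_2 \to N_1[1]$, with $N_1, N_2 \in \cT_c$. Choose $N_1 \to N_1'$ with $N_1' \in \cF_c$ and $r$-connective fiber. Then choose $N_2 \to N_2'$ of the same kind, such that $N_2 \to N_1'[1]$ factors through $N_2'$. The fiber $N'$ of $N_2' \to N_1'[1]$ lies in $\cF_c$, and the induced map $N \to N'$ has $r$-connective fiber. For tensor products, note that the tensor product of two convergent towers of connective motives converges.

Objects of $\cF_0$ are dualizable, so (3) holds for them. The general case follows from (1) and Lemma \ref{lem:conv}(2).
\end{proof}

The next lemma is a form of the Eilenberg--Moore theorem; compare \cite[\S2.3]{BHop}.

\begin{lemma} \label{lem:EM}
Let $c \ge 1$ and let $F \to E \to B$ be a fiber sequence of pointed motivic spaces. Suppose that $B$ is simply connected as a Nisnevich sheaf, that $\Mt(E) \in \cT_c$ and that $\Mt(B) \in \cT_{c+1}$. Then $\Mt(F) \in \cT_c$ and
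\[ C^*(E) \otimes_{C^*(B)} H \simeq C^*(F). \]
In particular, if $E$ and $B$ are affine then so is $F$.
\end{lemma}
\begin{proof}
Consider the cobar construction $E \times B^\bullet$, a pointed cosimplicial object under $F$. Put $N_s = \Tot_s M(E \times B^\bullet)$. Then $N_0 = M(E)$, and the fiber of $N_s \to N_{s-1}$ is
\begin{equation} \label{eq:layer}
M(E) \otimes (\Mt(B)[-1])^{\otimes s}.
\end{equation}

We claim that the tower $M(F) \to N_\bullet$ converges. For a fibration of topological spaces with simply connected base, $C_*(F;\F_p)$ is the limit of the analogous tower \cite{Dwyer}. The analog of \eqref{eq:layer} is $s$-connective, so the fiber of the map from $C_*(F;\F_p)$ to the $s$-th stage is $s$-connective. Now $\Tot_s$ is a finite limit, so it commutes with stalks and with exact functors. Applying the topological statement to the stalks of our fiber sequence proves the claim.

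For $s \ge 1$ the motive \eqref{eq:layer} lies in $\cT_c$, by Lemma \ref{lem:T}(2). Split off the summand $H$ given by the base points. Lemma \ref{lem:T}(1,2) then shows that $\Mt(F) \in \cT_c$.

By Lemma \ref{lem:conv}(2), $C^*(F) = \colim N_s^\vee$ is the geometric realization of $C^*(E \times B^\bullet)$. By Lemma \ref{lem:T}(3), this simplicial object is the bar construction computing $C^*(E) \otimes_{C^*(B)} H$. For the last assertion, apply $\Spec$, which turns this pushout into a pullback.
\end{proof}

\section{Normed cochains II: main theorem}
\label{sec:main}

We now combine the results of the last two sections. If $p = 2$, we again assume that $-1$ is a sum of squares in $k$.

\begin{proposition} \label{prop:KN}
Let $c \ge 1$ and $N \in \cT_c$. Then $\Mt(K(N)) \in \cT_c$ and $K(N)$ is affine.
\end{proposition}
\begin{proof}
\textbf{The case of a Tate motive.}
Let $N = H(n)[m]$ with $n \ge 0$. We may assume that $c = m - n$.

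Suppose first that $m \ge 2n$. Then $K(N)$ is affine by Corollary \ref{cor:K-affine}. By Theorem \ref{thm:voev} and the discussion after it, $\Mt(K(N))$ is a sum of motives $H(n_i)[m_i]$ with $n_i \ge 0$, and each value of $m_i - n_i$ occurs finitely often. The sheaf $K(N)$ is $c$-connective, hence so are its reduced motive and all the summands. Thus $m_i - n_i \ge c$ and $\Mt(K(N)) \in \cT_c$.

For $n < m < 2n$ we use descending induction on $m$, applying Lemma \ref{lem:EM} to the fiber sequence $K(m,n) \to * \to K(m+1,n)$. The base is $(c+1)$-connective, so it is simply connected.

\textbf{The case $N \in \cF_c$.}
We use induction on the number of Tate motives from which $N$ is built. There is a fiber sequence $H(n)[m] \to N \to N'$ with $n \ge 0$ and $m - n \ge c$, in which $N' \in \cF_c$ is built from fewer. Apply Lemma \ref{lem:EM} to $K(N) \to K(N') \to K(m+1,n)$.

\textbf{The general case.}
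Choose a convergent tower $N \to N_\bullet$ with terms in $\cF_c$. If the fiber of $N \to N_s$ is $r$-connective, then so are the fibers of $K(N) \to K(N_s)$ on stalks. Hence so is the fiber of $\Mt(K(N)) \to \Mt(K(N_s))$. The tower of these motives therefore converges, and $\Mt(K(N)) \in \cT_c$ by Lemma \ref{lem:T}(1). By Lemma \ref{lem:conv}(2) we have $C^*(K(N)) \simeq \colim C^*(K(N_s))$, and so
\[ \Spec C^*(K(N)) \simeq \lim \Spec C^*(K(N_s)) \simeq \lim K(N_s) \simeq K(N). \qedhere \]
\end{proof}

\begin{theorem} \label{thm:main}
Let $k$ be a perfect field and $p \ne \operatorname{char}(k)$ a prime. If $p = 2$, assume that $-1$ is a sum of squares in $k$. Let $X$ be a pointed motivic space of finite Tate type. Then there is a natural equivalence $X^\wedge \simeq \Spec C^*(X)$ under $X$. For every motivic space $Y$ it induces an equivalence
\[ \Map(Y, X^\wedge) \simeq \Map_{\NAlg_{\bar H}}(\bar C^*(X), \bar C^*(Y)). \]
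\end{theorem}
\begin{proof}
Recall that $\mathbb T X = K(\Mt(X))$. By Proposition \ref{prop:KN} and induction, all the spaces $\mathbb T^j X$ with $j \ge 1$ are affine and of finite Tate type. Consider the commutative square
\[
\begin{CD}
X @>>> \Tot \mathbb T^{\bullet+1} X \\
@V{\alpha_X}VV @VV{\Tot \alpha}V \\
\Spec C^*(X) @>>> \Tot \Spec C^*(\mathbb T^{\bullet+1} X).
\end{CD}
\]
We have just seen that the right hand map is an equivalence.

The functor $\Mt$ is left adjoint to $K$, so the coaugmented cosimplicial object $\Mt(X) \to \Mt(\mathbb T^{\bullet+1} X)$ is split. Dually, $C^*(\mathbb T^{\bullet+1} X) \to C^*(X)$ is a split augmented simplicial object of $\DM(k)$. It is thus a colimit diagram in $\DM(k)$, and hence also in $\NAlg_H$. So the bottom map is an equivalence too. This proves the first assertion.

By Lemma \ref{lem:T}(3) we have $\bar C^*(X) \simeq C^*(X) \otimes_H \bar H$. Hence
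\[ \Map_{\NAlg_{\bar H}}(\bar C^*(X), \bar C^*(Y)) \simeq \Map_{\NAlg_H}(C^*(X), \bar C^*(Y)), \]
and the second assertion follows from \eqref{eq:adj}.
\end{proof}

\begin{corollary} \label{cor:main}
Let $k$ and $p$ be as in Theorem \ref{thm:main}, and let $X$ and $X'$ be of finite Tate type.
\begin{enumerate}
\item If $X$ is complete, then $\bar C^*: \Map(Y,X) \to \Map_{\NAlg_{\bar H}}(\bar C^*(X), \bar C^*(Y))$ is an equivalence for every motivic space $Y$.
\item If $\bar C^*(X) \simeq \bar C^*(X')$ in $\NAlg_{\bar H}$, then $X^\wedge \simeq X'^\wedge$ as motivic spaces.
\item The spaces $K(N)$ with $N \in \cT_1$ are complete and of finite Tate type. So is any space obtained from a point by finitely many principal fibrations, classified by pointed maps to spaces $K(m+1,n)$ with $0 \le n < m$.
\end{enumerate}
\end{corollary}
\begin{proof}
Assertion (1) is immediate from the theorem, and (2) follows from it by the Yoneda lemma. The theorem also shows that a space of finite Tate type is complete if and only if it is affine. So (3) follows from Proposition \ref{prop:KN} and Lemma \ref{lem:EM}.
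\end{proof}

\begin{remark}
As in topology, the coefficients cannot be replaced by $\F_p$. The Frobenius of $\Fb_p$ defines an action of $\Z$ on $\bar H \in \NAlg_H$ with homotopy fixed points $H$. The maps $\alpha$ are equivariant for the trivial action on their source. So for $X$ of finite Tate type, the induced action on $\Spec C^*(X) \simeq X^\wedge$ is trivial, and
\[ \Map_{\NAlg_H}(C^*(X), C^*(Y)) \simeq \Map(Y, X^\wedge)^{h\Z} \simeq \Map(Y \times S^1, X^\wedge). \]
\end{remark}

\begin{remark} \label{rmk:limits}
The hypothesis for $p = 2$ was used once, to make the ideal $\mathfrak n$ in the proof of Theorem \ref{thm:AS} nilpotent. Over a formally real field, the class of $-1$ in $\Lambda$ is not nilpotent and our argument does not apply.

To treat targets whose motive is not Tate, one would need an analog of Theorem \ref{thm:AS} for the spaces $K(M(U)(n)[m])$, with $U$ an arbitrary smooth projective variety. Our proof relies on the $\Lambda$-modules $\pi^{**}$ detecting equivalences, and so it does not extend to that case.
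\end{remark}

\end{document}
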